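# GENUS-PRESERVING MOVES FOR HEEGAARD SPLITTINGS OF ATOROIDAL 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the Reidemeister–Singer theorem, two Heegaard splittings of a 3-manifold become equivalent if their genus is allowed to grow. The present paper replaces stabilization by finitely many moves which never raise the genus. Each move is given by a "template": a manifold with two Heegaard surfaces, which remain Heegaard surfaces however the manifold is reglued along a third surface. For each $g$, finitely many templates produce all pairs of strongly irreducible splittings of genus at most $g$ of all closed orientable atoroidal 3-manifolds. The resulting moves are complete in every genus for non-Haken manifolds, and in genus two for all atoroidal manifolds. The proof cuts a hyperbolic manifold into a bounded part and boundedly many product regions, with no assumption on its injectivity radius.

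## 1. Introduction

A closed orientable 3-manifold can be described by a Heegaard diagram or by a crystallization, and two descriptions of the same manifold are related by known elementary moves. These moves change the genus, so they give no equivalence criterion within one fixed genus. Grasselli, Mulazzani and Nedela [GMN] considered this difficulty in genus two, where manifolds are coded by admissible 6-tuples of integers [CaG]. They found a transformation preserving both the manifold and the genus, and recorded as open the problem of finding a complete set of such moves. Here we study that problem in arbitrary genus.

Handle slides relate all the diagrams of a single Heegaard splitting. The real question is therefore how two different splittings of one manifold can be related. In genus two, Rubinstein and Scharlemann [RS] described the possibilities by an explicit case analysis, completed by Berge and Scharlemann [BS]. We know of no such description in any higher genus. There are finiteness and classification theorems for one manifold at a time [Jo], [Li], [CGK]. There are also results for special families, such as Dehn fillings of a fixed manifold [MR], [FP] and splittings with a large subsurface distance [JMM].

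We prove that a finite description exists in every genus (Theorem 1). All pairs of strongly irreducible splittings of genus at most $g$, in all atoroidal manifolds, arise from finitely many templates. Each template defines a move whose parameter ranges freely over a mapping class group. As a consequence, two genus $g$ splittings of a non-Haken manifold differ by a single move from a finite list depending only on $g$ (Corollary 12). In genus two this applies to all atoroidal manifolds, and hence to their 6-tuples (Corollary 13). The form of the statement, and the word "template", come from the Markov theorem without stabilization of Birman and Menasco [BM].

The main step is a decomposition of hyperbolic manifolds into a bounded part and long product regions (Theorem 9). Biringer and Souto [BiS] obtained such a decomposition for manifolds of bounded rank, assuming a lower bound on the injectivity radius. Without that bound the products may have boundary on Margulis tubes, like the bands of Bowditch [Bow]. We then show that regluing across these products preserves handlebodies. This uses the principle, exploited for instance in [HTT], that a surface of bounded area cannot cross a long product essentially.

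The templates are obtained by compactness and are not listed explicitly. Toroidal manifolds, and irreducible splittings which are weakly reducible, are not treated.

## 2. Preliminaries

All 3-manifolds are orientable. *Atoroidal* means irreducible and without incompressible tori. *Non-Haken* means irreducible and without two-sided incompressible surfaces. A Heegaard surface is *strongly irreducible* if every compressing disc on one side meets every compressing disc on the other.

A *surgery* on a surface $F$ is the usual cut-and-paste along a disc meeting $F$ exactly in its boundary. It is *essential* if that boundary is essential in $F$.

Besides geometrization and Kneser–Haken finiteness, we use the following results.

**(P1)** In a compression body, a connected incompressible surface whose boundary, possibly empty, lies in the negative boundary is parallel into the negative boundary. In $Y\times I$, an incompressible surface bounded by essential curves of $\partial Y\times I$ is isotopic to a union of levels and of annuli close to $\partial Y\times I$ (see [W2, §3]).

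**(P2)** In an irreducible manifold, the result of compressing a subsurface of the boundary as far as possible, and discarding spheres, is unique up to isotopy [Bo].

**(P3)** A strongly irreducible Heegaard surface $\Sigma$ of a closed Riemannian 3-manifold $M$ is isotopic to one of the following [KLS, Theorem 1.2]:

- a minimal surface $\Gamma$ of index at most one;
- the boundary of a thin neighbourhood of a one-sided minimal surface $\Gamma$ with stable double cover, with a small vertical handle attached.

In both cases the complement of a thin neighbourhood of $\Gamma$ consists of handlebodies, which we call the *sides* of $\Gamma$.

**(P4)** Let $C$ be a Riemannian handlebody with strictly mean convex boundary, and consider the isotopies shrinking $\partial C$ onto a spine. If the infimum of their maximal areas exceeds the area of $\partial C$, it equals $\sum n_i\,\mathrm{area}(\Gamma_i)$ for some closed embedded minimal surfaces $\Gamma_i$ and positive integers $n_i$ [MN, Theorem 2.1]. The genus bound of [Ke] gives $-\sum n_i\chi(\Gamma_i)\le 2\,\mathrm{genus}(C)$.

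**(P5)** Embedded minimal surfaces of bounded area and index at most one, in smoothly converging metrics, subconverge smoothly with finite multiplicity away from at most one point. Near that point they consist of graphical discs and one standard catenoidal neck [CKM, Theorem 1.17 and §3].

**(P6)** Let a strongly irreducible Heegaard surface meet the boundary of a solid torus $V$ in essential non-meridional curves. Then it meets $V$ in boundary-parallel annuli, to which at most one handle is attached, along an arc parallel to an arc of $\partial V$ joining two of the curves [Sc, Theorem 3.3].

Suppose that $M$ is hyperbolic in (P3), and that $\Sigma$ has genus at most $g$. By Gauss–Bonnet, $\Gamma$ (or its double cover) has area less than $4\pi g$. A small conformal change makes the boundary of $M$ cut along $\Gamma$ strictly mean convex, keeping the curvature below $-1/2$.

Hence (P4) and Gauss–Bonnet give each side $C$ a *sweepout*: an isotopy $S_t$, $t\in[0,1]$, of surfaces in $\mathrm{int}\,C$ of area less than
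$$a=10\pi g.$$
Here $S_0$ is parallel to $\partial C$, and $S_1$ bounds a regular neighbourhood of a spine. They may be taken as close to $\partial C$ and to the spine as we wish.

## 3. Templates and moves

Let $N$ be a closed 3-manifold and let $Y\subset N$ be a compact orientable surface, possibly empty, disconnected or with boundary. Let $x$ be an orientation-preserving homeomorphism of $Y$ which preserves each component and fixes $\partial Y$ pointwise. Denote by $N_x$ the manifold obtained by cutting $N$ along $Y$ and regluing by $x$.

A *template* is a quadruple $(N,Y,\Sigma,\Sigma')$, where $\Sigma$ and $\Sigma'$ are closed surfaces in $N-Y$ which are Heegaard surfaces of $N_x$ **for every** $x$. It *carries* a triple $(M,\Sigma_1,\Sigma_2)$ if, for some $x$, a homeomorphism $N_x\to M$ takes $\Sigma$ and $\Sigma'$ to surfaces isotopic to $\Sigma_1$ and $\Sigma_2$ respectively.

If $\Sigma$ and $\Sigma'$ both have genus $g$, the replacement
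$$(N_x,\Sigma)\longleftrightarrow (N_x,\Sigma')$$
is the *genus $g$ move* of the template. It changes neither the manifold nor the genus.

*EXAMPLE* – A Seifert manifold over $S^2$ with three exceptional fibres has three vertical Heegaard surfaces of genus two. Each is a Heegaard surface of the exterior of these fibres, and so of all its Dehn fillings. Any two of them form a template, with $Y$ the union of three small tori around the exceptional fibres.

**Theorem 1.** *For every $g\ge2$ there is a finite set of templates with the following property. If $\Sigma,\Sigma'$ are strongly irreducible Heegaard surfaces, of genera between $2$ and $g$, of a closed atoroidal 3-manifold $M$, then one of these templates carries $(M,\Sigma,\Sigma')$.*

We first dispose of the Seifert manifolds.

**Lemma 2.** *Finitely many templates carry all the triples of Theorem 1 in which $M$ is not hyperbolic.*

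*Proof.* By geometrization, $M$ is Seifert fibred over $S^2$ with at most three exceptional fibres. There are exactly three, since $S^3$ and lens spaces have no irreducible splitting of genus at least two [W1], [BO]. By [MS], each of the two surfaces is vertical or horizontal. The Example covers pairs of vertical surfaces.

A horizontal surface is associated with a fibre $f$ whose exterior is a surface bundle, with fibre $Q$ having a single boundary curve which meets the meridian of $f$ once. The surface consists of two copies of $Q$ joined by an annulus near $f$. It is determined by $f$, since the exterior has first Betti number one. As $Q$ has bounded genus and the monodromy is periodic, only finitely many exteriors occur.

The fillings of a given exterior whose meridians meet $\partial Q$ once are obtained from each other by regluing along an annulus containing $f$. The horizontal surface, pushed off this annulus, is a Heegaard surface of all of them. So are the vertical surfaces, if $f$ is exceptional.

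There remain the cases in which $f$ is regular, or the two surfaces are horizontal for different fibres. Then the multiplicity of $f$ is bounded, so only finitely many fillings occur. Templates with $Y=\emptyset$ carry these. ∎

The hyperbolic case occupies Sections 4–7. There are only countably many templates up to homeomorphism. If Theorem 1 failed, we could enumerate them and choose hyperbolic triples $(M_n,\Sigma_n,\Sigma'_n)$ not carried by the first $n$. It therefore suffices to show that *every sequence of hyperbolic triples has a subsequence carried by one template*.

*NOTATION* – We fix such a sequence and usually omit the index $n$. *Bounded* means bounded independently of $n$, and a *bounded set* is a set of bounded cardinality. We pass to subsequences freely, so that each quantity considered is either bounded or tends to infinity. The surfaces $\Sigma,\Sigma'$ are placed as in (P3), with minimal surfaces $\Gamma,\Gamma'$.

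## 4. Tubes and cells

Fix a Margulis constant and a large number $D=D(g)$, and let $d\in[D-1,6gD+1]$. For each closed geodesic of $M$ shorter than $\varepsilon$, take its Margulis tube and remove a collar of width $d$. The resulting convex solid tori are the *tubes*. We choose $\varepsilon=\varepsilon(g)$ so small that every meridian disc of a tube has area greater than $a$.

Let $Z$ be the closure of the complement of the tubes. It has uniformly bounded geometry. So it has a smooth triangulation of bounded valence, whose simplices are small and uniformly diffeomorphic to a standard one. A *cell* is a tetrahedron of $Z$ or a tube. Vertices and edges are always those of $Z$. Note that a tube may be adjacent to an unbounded number of tetrahedra.

A surface has *bounded complexity* on a set of tetrahedra if its part in them is, after a cell-preserving isotopy, a union of boundedly many triangles, each affine in some tetrahedron.

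By the monotonicity formula, the part of $\Gamma\cup\Gamma'$ within distance $2$ of $Z$ is covered by boundedly many unit balls. Hence only boundedly many cells lie within distance $1$ of $\Gamma\cup\Gamma'$.

**Lemma 3.** *The number $d$ can be chosen so that the following hold for $\Sigma$, and likewise for $\Sigma'$.*

a) *An isotopy preserving $Z$, supported within distance $1$ of $\Gamma$, gives $\Sigma\cap Z$ bounded complexity.*

b) *For each tube $V$, the surface $\Sigma\cap V$ consists of a surface as in (P6), possibly empty, and of boundary-parallel discs lying at bounded depth in $V$.*

*Proof.* Let $\widehat\Gamma$ be $\Gamma$ or, in the one-sided case, its double cover. Call one of the numbers $D,2D,\dots,6gD$ *bad* if, for some $d$ within $1$ of it, a curve of $\widehat\Gamma$ on $\partial Z$ is null-homotopic in $M$ but essential in $\widehat\Gamma$.

Curves belonging to two different bad numbers are disjoint. If they were parallel in $\widehat\Gamma$, the annulus between them would lift to a minimal annulus in $\mathbf H^3$, of area less than $a$, with boundary curves at distance at least $D-2$. Monotonicity excludes this for large $D$. So at most $3g-3$ numbers are bad, and some number is good for both $\Gamma$ and $\Gamma'$.

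Take geometric limits at the centres of the balls above, and apply (P5). Choose $d$ near the good number so that, in the limit, $\partial Z$ is transverse to the surfaces and misses the neck points. Then the isotopy type of $\Sigma\cap Z$ in these regions is eventually constant, which gives a). In the one-sided case we put the vertical handle inside $Z$.

A curve of $\Gamma\cap\partial V$ which is null-homotopic in $M$ now bounds a disc in $\Gamma$. This disc lies in $V$, by the convex hull property. Its area is less than $a$, so it is not a meridian disc, and by monotonicity in $\mathbf H^3$ its depth is bounded. After pushing these discs out of $V$ we can apply (P6). ∎

A connected surface is *cyclic* if the image of its fundamental group in $\pi_1M$ is cyclic, possibly trivial.

**Lemma 4.**

a) *If some spheres lie in a bounded set of cells, then the balls which they bound contain, altogether, a bounded set of vertices.*

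b) *Let $K$ be a cyclic surface of bounded complexity, properly embedded in $Z$. There is a bounded set of vertices such that every edge path with both ends outside this set meets $K$ an even number of times.*

*Proof.* a) The tetrahedra outside the given set $U$ form boundedly many face-connected regions. Let $\Omega$ be such a region lying in a ball, and lift it to a compact subset of $\mathbf H^3$. Since the tubes are convex, every extreme point of its convex hull lies on a lift of a tetrahedron of $U$. Only boundedly many tetrahedra of $\Omega$ touch tetrahedra of $U$. So the lift lies in the convex hull of boundedly many points, and has bounded volume.

b) Cap each null-homotopic boundary curve of $K$ by a geodesic cone in its tube. Let $H$ be the image of $\pi_1K$. If $H$ is trivial, lift the capped surface to $\mathbf H^3$ and cone it to one of its points. Otherwise lift it to $\mathbf H^3/H$ and contract it along perpendiculars onto the closed geodesic. Any remaining boundary curves lie on a tube about this geodesic, and stay in it.

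The track of this homotopy meets $Z$ only within a bounded distance of $K$. This is clear if $H$ is trivial. Otherwise, each point of the lifted surface is moved a bounded distance by a nontrivial element of $H$. Along the perpendicular this displacement decreases exponentially until the axis is reached, whereas it is bounded below over $Z$.

So the track contains boundedly many vertices. It is a mod 2 chain whose boundary in $\mathrm{int}\,Z$ is $K$, and the claim follows. ∎

Fix $\delta<1/2$, small compared with the injectivity radius near $Z$.

**Lemma 5.** *Let $\mathcal A$ be a set of tetrahedra, with $\delta$-neighbourhood $O$. There is a random diffeomorphism $h$, isotopic to the identity with support in $O$, with the following properties. If a smooth closed surface $S$ bounds a region $E$, then $h(S)$ is almost surely transverse to the simplices of $\mathcal A$. Moreover, the two quantities*

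- *the expected number of points of $h(S)$ on the edges of $\mathcal A$,*
- *$\sum_v\min(q_v,1-q_v)$, over the vertices $v$ of $\mathcal A$, where $q_v$ is the probability that $v\in h(E)$,*

*are at most a bounded multiple of $\mathrm{area}(S\cap O)$.*

*Proof.* Take balls of radius $\delta$ in $O$, with bounded overlap, whose concentric quarter balls cover $\mathcal A$. In each ball take a compactly supported diffeomorphism which, on the half ball, is a coordinate translation by a vector $p_i$. Choose the $p_i$ independently and uniformly from a small fixed ball of $\mathbf R^3$, and let $h$ be the composition. All partial compositions are uniformly bilipschitz and close to the identity.

Transversality follows from Sard's theorem. For a surface $S'$ and an arc $e$ in $\mathbf R^3$, the area formula gives
$$\int\#\big((S'+p)\cap e\big)\,dp\le \mathrm{area}(S')\,\mathrm{length}(e).$$
Applying this in each ball, with the other vectors fixed, gives the first estimate. The point $h^{-1}(v)$ has bounded density in the $\delta$-ball about $v$, so the second follows from the relative isoperimetric inequality. ∎

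## 5. Subbodies and sweeps

Let $C\subset M$ be a handlebody of genus at most $g$ whose boundary meets boundedly many cells. A *subbody* of $C$ is a compact submanifold $E\subset\mathrm{int}\,C$, possibly empty, such that $\overline{C-E}$ is a compression body with positive boundary $\partial C$ and negative boundary $\partial E$, containing no spheres. Thus $E$ is a union of handlebodies obtained by cutting $C$ along discs.

The subbody is *proper* if $\overline{C-E}$ is not a product. Each of its components then has smaller genus than $C$.

A surgery on $\partial E$ inside $C$, followed by deletion of spheres, again gives the boundary of a subbody. If the surgery is essential, its disc lies in $E$ and the new subbody is proper.

Write $A\approx B$ if the sets of vertices contained in $A$ and in $B$ differ by a bounded set.

**Lemma 6.** *Let $E,E'$ be subbodies of $C$ whose boundaries are transverse and meet boundedly many cells. There is a subbody $E\wedge E'$ of $C$ such that:*

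a) *$E\wedge E'\approx E\cap E'$, and away from $\partial E'$ its boundary consists of whole components of $\partial E-\partial E'$;*

b) *it lies in $E'$, and its part in each component of $E'$ is a subbody of that component.*

*Proof.* Surger $\partial E$ along the intersection curves which are trivial in $\partial E'$. Then surger it along discs outside $E'$ until its part outside $E'$ is incompressible, discarding spheres lying outside $E'$. By (P1), that part can be pushed across regions of parallelism to lie just inside $E'$.

So far no vertex of $E'$, apart from those near $\partial E'$, has changed sides. Now delete the remaining spheres. By Lemma 4a) this gives a subbody $E''$ satisfying a).

For b), compress $\partial E'$ as far as possible into $E'-E''$, and delete spheres. The result is incompressible in $\overline{C-E''}$. By (P1), each of its components is parallel to a component of $\partial E''$. The region of parallelism does not contain $\partial C$, so it lies on the inner side. Hence $E''$ is obtained from $E'$ by cutting along discs. ∎

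Let $U$ be a bounded set of cells which contains every tube meeting one of its tetrahedra. We say that a surface $F$ is *tidy outside $U$* if:

- it has bounded complexity on the tetrahedra not in $U$;
- it meets each tube not in $U$ in incompressible annuli or meridian discs;
- no curve of $F\cap\partial Z$ missing the tetrahedra of $U$ is trivial in $\partial Z$.

A *patch* of $F$ is a component of $F\cap Z$ which misses the tetrahedra of $U$.

A *sweep* of $C$ is a sequence of subbodies $E_0,\dots,E_m$ such that all the surfaces $\partial E_j$ are tidy outside one bounded set $U$, and
$$C\approx E_0,\qquad E_j\approx E_{j+1},\qquad E_m\approx\emptyset .$$
All bounds are to be independent of $j$. The length $m$ need not be bounded, and the subbodies need not be nested.

**Lemma 7.** *Each side $C$ of $\Gamma$ has a sweep.*

*Proof.* Let $\mathcal A$ consist of the tetrahedra in $C$ at distance more than $1$ from $\Gamma$. Apply Lemma 5 to the sweepout $S_t$, and let $X_t$ be the set of vertices with $q_v(t)\ge1/2$.

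For each $t$ there is an $h$ such that $h(S_t)$ meets the edges of $\mathcal A$ boundedly often, and encloses a set of vertices differing boundedly from $X_t$. The functions $q_v$ are continuous. So for nearby $t,t'$, every vertex in which $X_t$ and $X_{t'}$ differ has $\min(q_v,1-q_v)\ge1/4$, and there are boundedly many such vertices. We may assume that $X_0$ contains all vertices of $\mathcal A$ and that $X_1$ is empty. A fine subdivision of $[0,1]$ thus gives subbodies satisfying the required relations $\approx$.

To make their boundaries tidy, perform the following surgeries.

1. Remove the closed curves in the faces of $\mathcal A$, and compress inside its tetrahedra until only discs and spheres remain.
2. Surger along the curves which bound discs in $\partial Z$ contained in $\mathcal A$. A trivial curve in $\mathcal A$ has bounded length, so its disc has bounded size. The trivial curves left over therefore lie within a bounded distance of the tetrahedra near $\Gamma$. Choose $U$ to contain these tetrahedra and that neighbourhood.
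3. Compress as far as possible inside the tubes not in $U$.

Finally delete all spheres. Those inside a single cell enclose no vertex, and Lemma 4a) applies to the others. ∎

## 6. From sweeps to blocks

A *block* is a submanifold $P\cong Y\times I$ of $M$, with $Y$ a connected non-cyclic surface, together with a sequence of levels $Y_0,\dots,Y_k$ called *cross-sections*. The first and last are the *ends* $Y\times\partial I$. We require that:

- $k\to\infty$ as $n\to\infty$;
- the *vertical boundary* $\partial Y\times I$ lies on tubes whose interiors miss $P$;
- no cell, other than these tubes, meets two cross-sections;
- each cross-section has bounded complexity, and meets the other tubes in longitudinal annuli or meridian discs.

The block *avoids* a set of cells if it misses the tetrahedra of the set and the interiors of its tubes.

A set of vertices is *coverable* if the following holds, after passing to a subsequence. Given any bounded set $U$ of cells, any bounded family of disjoint blocks can be enlarged, by blocks avoiding $U$, to a bounded disjoint family containing all but boundedly many vertices of the set.

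A finite union of coverable sets is coverable. So is a neighbourhood of bounded radius of a coverable set in the 1-skeleton, because an edge path can leave a block only through its ends.

**Lemma 8.** *Let $R\subset M$ be homeomorphic to $S\times I$, with $S$ closed of genus at most $g$. Let $U_0$ be a bounded set of cells containing those which meet $\partial R$. Let $\mathcal G$ be any family of incompressible surfaces in $R$, with boundary in $S\times\{0\}$, which are uniformly tidy outside $U_0$. Then the vertices of the tetrahedra met by their non-cyclic patches form a coverable set.*

*Proof.* We enlarge the family of blocks and a bounded set $U\supset U_0$ of cells in a bounded number of rounds. At all times $U$ contains the cells to be avoided, and the cells meeting the ends of the blocks chosen so far.

Each round begins as follows.

1. Add to $U$ the tetrahedra met by those components of the surfaces $G\cap Z$, $G\in\mathcal G$, which already meet a tetrahedron of $U$. By tidiness, $U$ remains bounded.
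2. Let $\mathcal V$ be the set of tubes which belong to $U$ or meet a tetrahedron of $U$.
3. Add to $U$ the tubes of $\mathcal V$, and one tetrahedron adjacent to each. If such a tube has boundedly many adjacent tetrahedra, add all of them.

A *sheet* is a component $Q$ of some $G-\mathrm{int}\bigcup\mathcal V$ which contains a non-cyclic patch. By 1 and 2, it misses the tetrahedra of $U_0$ and lies in $\mathrm{int}\,R$. Its *support* is the set of cells outside $\mathcal V$ which it meets. Its *order* is the number of curves of $Q\cap\partial Z$ interior to $Q$, and is bounded.

We shall add blocks and cells so that

$(*)$ *every sheet lies in a block or meets a cell of $U-\mathcal V$.*

This suffices. Indeed, consider a sheet of the second kind at the start of the next round. If it has order zero, it is a single patch and is absorbed into $U$. Otherwise one of its interior curves lies on a tube of the new $\mathcal V$, so its non-cyclic patches now lie in sheets of smaller order. Hence the process ends after boundedly many rounds.

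To obtain $(*)$, choose a maximal family $\mathcal Q$ of sheets whose supports are disjoint from each other and from $U$. Their boundary curves have bounded length, and by 3 they lie on tubes with unbounded boundary. The meridians of such tubes have unbounded length. So these curves are essential in $M$. Consequently each $Q\in\mathcal Q$ is $\pi_1$-injective in $R$, and $\chi(Q)<0$.

On each tube of $\mathcal V$ which they meet, these curves cut the boundary into annuli. Remove the annuli which meet tetrahedra of $U$, and thicken what remains slightly. This gives boundedly many annuli $A\subset\mathrm{int}\,R$, containing all the curves. Let $A^+$ be a thin collar of $A$ inside its tube.

Divide $\mathcal Q$ into boundedly many classes, according to which annuli $A$ a sheet meets. Fix a class, and let $R'$ be $R$ minus the interiors of the corresponding solid tori $A^+$. The cores of these solid tori form a link isotopic to a multicurve on one sheet. By (P1), it is isotopic to a multicurve on a level of $R$. Thus $R'$ is irreducible and has one of finitely many homeomorphism types.

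The sheets of the class are incompressible in $R'$. They have negative Euler characteristic and boundary on tori, so they are also boundary-incompressible. By Kneser–Haken finiteness, all but boundedly many of their complementary regions are products between two sheets. Call these *layers*.

Discard the layers whose vertical boundary is not contained in the annuli $A$; there is at most one for each annulus. Discard also those containing a cell of $U$. The remaining layers avoid $U$, and form boundedly many runs of consecutive layers.

A run of unbounded length is a block, with its sheets as cross-sections. Only the condition on annuli needs comment. A tube in the support of a sheet lies in $R$. The core of an annulus of the sheet is homotopic to an essential simple curve of $S$, so it is primitive in $\pi_1R$. It is therefore a longitude of the tube.

Take the runs of all classes one at a time, each time discarding again the layers which fail to avoid the current $U$. Each resulting block lies inside a block already chosen or is disjoint from all of them. In the latter case choose it, and add the cells meeting its ends to $U$. At the end, boundedly many members of $\mathcal Q$ do not lie in chosen blocks. Add their supports to $U$.

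Now let $Q$ be a sheet meeting no cell of $U-\mathcal V$. By maximality, its support shares a cell with that of a member of $\mathcal Q$. This member lies in a block. The cell does not meet the ends of that block, so it lies inside it. As $Q$ is connected and cannot cross the boundary of the block, it lies in the block. This proves $(*)$. ∎

**Theorem 9.** *For every bounded set $U$ of cells there is, after passing to a subsequence, a bounded family of disjoint blocks which avoid $U$ and contain all but boundedly many tetrahedra of $Z$.*

*Proof.* By Lemma 7, it suffices to show that the vertices of a handlebody $C$ with a sweep $E_0,\dots,E_m$ form a coverable set. We use induction on the genus. Put $F_j=\partial E_j$ and $R_j=\overline{C-E_j}$, and make the $F_j$ pairwise transverse.

Suppose that every curve of $F_i\cap F_j$ is trivial in both surfaces or in neither. Surger $F_i$ along the trivial ones, delete spheres, and let $G_{ij}$ be the part of the result lying in $R_j$.

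Call $j$ *critical* if one of the following holds:

- (i) $E_j$ is proper;
- (ii) for some $i<j$, a curve of $F_i\cap F_j$ is trivial in exactly one of the two surfaces;
- (iii) for some $i<j$, the surface $G_{ij}$ is defined and is compressible in $R_j$.

*Step 1. If no index $\le k$ is critical, the vertices of $R_k$ form a coverable set.*

Here $R_k$ is a product, and the surfaces $G_{ik}$, $i<k$, are incompressible in it. They are uniformly tidy outside a bounded set $U_0$, which contains the exceptional cells of the sweep and the cells meeting $\partial R_k$.

Let $u$ be a large constant, and let $v$ be a vertex of $R_k$ sufficiently far from the tetrahedra of $U_0$. Choose a connected subgraph $B\subset R_k$ of the 1-skeleton with $u$ vertices, containing $v$. Then $E_0$ contains all but boundedly many vertices of $B$, and $E_k$ contains none. So some $F_i$, $i<k$, has at least $u/2-b$ vertices of $B$ on each side, where $b$ is independent of $u$.

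The surface $F_i$ has boundedly many patches. If all those meeting $B$ were cyclic, Lemma 4b) would put all but boundedly many vertices of $B$ on one side, with a bound independent of $u$. So for large $u$ some non-cyclic patch of $F_i$ meets $B$. It misses $F_k$ and lies in no disc of $F_i$, so it is a patch of $G_{ik}$.

Thus all but boundedly many vertices of $R_k$ lie within a bounded distance of non-cyclic patches of the $G_{ik}$. Lemma 8 completes the step.

*Step 2. Reduction of the genus.*

If no index is critical, then $C\approx R_m$ and we are done. Otherwise let $j$ be the first critical index, with $i$ as in (ii) or (iii), or $i=j$ in case (i). We claim that there is a proper subbody $E^*$, with boundary meeting boundedly many cells, which contains all but boundedly many vertices of $E_i\cap E_j$.

- In case (i), take $E^*=E_j$.
- In case (ii), the curve bounds a disc in one surface. Surger the other surface along the intersection curves in this disc, innermost first. One of these surgeries is essential. By Lemma 4a), the resulting proper subbody is $\approx E_i$ or $\approx E_j$.
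- In case (iii), the boundary of the compressing disc is essential in the surgered $F_i$, since the curves of $\partial G_{ij}$ are. Take $E^*=E_i\wedge E_j$, constructed starting with this compression.

Up to a bounded set, the vertices of $C-E^*$ lie in $R_i\cup R_j$. We have $R_j\approx R_{j-1}$, or $R_j\approx\emptyset$ if $j=0$. So these vertices form a coverable set by Step 1.

Each component $C'$ of $E^*$ has smaller genus than $C$. By Lemma 6, the subbodies $(E_l\wedge E^*)\cap C'$, $0\le l\le m$, form a sweep of $C'$. The induction hypothesis applies to $C'$. ∎

## 7. Regluing along blocks and tubes

Apply Theorem 9, with $U$ the set of cells within distance $1$ of $\Gamma\cup\Gamma'$. We first show that the terms of the sequence differ only by regluing.

Let $X$ be the closure of the part of $Z$ outside the blocks. Let $X^+$ be the union of $X$ with the boundaries of the blocks. It consists of boundedly many tetrahedra cut along surfaces of bounded complexity, together with boundedly many annuli and discs. By Lemma 3a), we may assume that $X^+$ does not depend on $n$, up to homeomorphism. We may assume the same of its orientation, its labelled boundary pieces, and the surfaces $\Sigma\cap Z$ and $\Sigma'\cap Z$.

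The complement of $X^+$ consists of the blocks and of boundedly many balls and solid tori, each contained in a tube.

A solid torus which is not a whole tube is bounded in part by a longitudinal annulus in the end of a block. This annulus meets $X$ only in its boundary. Changing the identification of $X^+$ by Dehn twists on it, we make the meridian of that solid torus independent of $n$.

For a whole tube $V$, the meridians $\mu_n$ are slopes on a fixed torus. We may assume that they are all equal or all distinct. In the second case we call $V$ *free*. Its radius then tends to infinity: either $\partial V$ is unbounded, or it is bounded and the meridians become long.

Let $V$ be free, and let $T_r\subset V$ be the torus at depth $r$. Fix a constant $\rho\ge1$ exceeding the depth of the discs of Lemma 3b). Call a slope *short* if it has length at most $a$ on some $T_r$ with $r\in[\rho,\rho+1]$, or if it is the slope of essential curves of $\Sigma$ or $\Sigma'$ on $\partial V$.

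We may assume that the short slopes form a fixed finite set. This is clear if $\partial V$ is bounded. Otherwise $\partial V$ has unbounded area and injectivity radius bounded below. It then has only one slope of bounded length, namely that of the vertical boundary of an adjacent block.

Only finitely many slopes meet two given distinct slopes once each. So we may assume that one of the following holds for all $n$.

- **(A)** Exactly one short slope $s$ meets $\mu_n$ once, and the others meet it at least twice. Let $Y_V$ be a thin annulus containing the core of $V$, with framing $s$. Regluing along $Y_V$ realizes exactly the meridians which meet $s$ once.
- **(B)** All short slopes meet $\mu_n$ at least twice. Let $Y_V$ be a small torus around the core. Regluing along $Y_V$ realizes all meridians.

Let $Y$ be the union of the surfaces $Y_V$ and of one interior cross-section of each block.

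**Lemma 10.** *Pass to a subsequence and fix any one term $(M,\Sigma,\Sigma')$. After isotopies of $\Sigma$ and $\Sigma'$ off $Y$, every term is homeomorphic to $(M_x,\Sigma,\Sigma')$ for some $x$, up to isotopy of each surface.*

*Proof.* A tube meeting $\Sigma$ or $\Sigma'$ has interior disjoint from the blocks. By Lemma 3b), each of the two surfaces can be pushed, inside such a tube, into a collar of its boundary. There it has one of finitely many forms, given its boundary curves. We may assume these forms constant.

Now extend the identification of $X^+$. It extends over the balls, and over the solid tori with constant meridian. It extends over a free tube after regluing along $Y_V$.

On a block, extend it from one end and the vertical boundary, using the product structure. The discrepancy at the other end is an orientation-preserving homeomorphism fixing the boundary. It is removed by regluing along the cross-section. ∎

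It remains to show that *every* regluing preserves the two splittings.

**Proposition 11.** *For large $n$, the surface $\Sigma$ is a Heegaard surface of $M_x$ for every $x$. The same holds for $\Sigma'$.*

*Proof.* Only the fact that the blocks avoid $U$ is used, so it suffices to treat $\Sigma$. Fix $x$, and let $C$ be a side of $\Gamma$, with sweepout $S_t$.

Call a free tube *inner* if $\Sigma$ meets it only in discs, or not at all, and its tori $T_r$, $r\ge\rho$, lie in $C$. In Steps 1–4 we show that $C$ remains a handlebody when it is reglued in its blocks and inner tubes.

*Step 1. Good marked subbodies.*

A *marking* of a subbody $E$ of $C$ consists of a cross-section of each block in $C$ and a core curve of each inner tube, all disjoint from $\partial E$. We can perform the regluing $x$ at these cross-sections, and by Dehn surgery on these cores. Call the marked subbody *good* if this turns $E$ into a union of handlebodies.

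Goodness is unchanged by isotopies of $\partial E$ which miss the marking. It is also unchanged by surgeries which miss the marking, followed by deletion of spheres. Indeed, no component of the marking lies in a ball, so an inessential surgery amounts to an isotopy missing the marking. An essential surgery cuts both $E$ and its regluing along a disc. A manifold is a union of handlebodies if and only if the result of such a cut is.

*Step 2. Cleaning $S_t$ in a block.*

Let $P$ be a block in $C$. For a cross-section $Y_j$ far from the ends, let $O_j$ be the union of the $\delta$-neighbourhood of the tetrahedra it meets and of the tubes inside $P$ which it meets. Fix an unbounded collection of indices for which these sets are pairwise disjoint, also for different blocks.

At most $3g$ tubes contain a loop of $S_t$ which is essential in $M$. For each such tube contains a simple one, and different tubes give disjoint, non-homotopic curves. Since also $\mathrm{area}(S_t)<a$, for large $n$ and every $t$ there are at least three indices $j$ such that $O_j$ contains no such tube and $S_t\cap O_j$ has very small area.

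For such an index, Lemma 5 gives an isotopy in $O_j$ after which $S_t$ misses the edges of the tetrahedra meeting $Y_j$. It then meets their faces in closed curves, which we shrink off $Y_j$. Each curve of $S_t\cap Y_j$ now lies in a single cell of $P$ and is null-homotopic there. So it is trivial in $Y_j$, and surgeries remove all these curves.

Call any sequence of isotopies and surgeries in $O_j$ which makes the surface disjoint from $Y_j$ a *cleaning at $j$*.

Suppose that $\partial E$ misses two cross-sections $Y_j,Y_l$ of $P$. We claim that goodness is the same whichever of them is marked. Surger $\partial E$ in the product $P'$ between them until it is incompressible there, with essential boundary curves. By (P1), it then consists of levels and of annuli near the vertical boundary, for a suitable product structure. We may take $x$ to be the identity near the boundary of the cross-section. The map $x\times\mathrm{id}$ of $P'$ then preserves $E\cap P'$ and converts one regluing into the other. This proves the claim.

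Cleanings at different indices have disjoint supports, so both can be performed, with spheres deleted afterwards. By Step 1 and the claim, they give the same answer as to goodness. Two cleanings at the same index can be compared through a cleaning at another index.

*Step 3. Cleaning $S_t$ in an inner tube.*

By the coarea formula, there is $r\in[\rho,\rho+1]$ such that $S_t$ meets $T_r$ transversely, in curves of total length less than $a$. These curves are trivial or have short slope. In particular none is a meridian. Let $V_r$ be the solid torus bounded by $T_r$.

A *cleaning at $r$* consists in surgering along the trivial curves, then compressing as far as possible inside $V_r$, and deleting spheres. What remains in $V_r$ is a set of boundary-parallel annuli. We mark a core of $V_r$ which is also a core of one of their complementary solid tori.

Once the trivial curves are removed, all curves on $T_r$ are essential in $M$. So every further compression in $V_r$ is an essential surgery, and is made into the subbody. By (P2), the resulting annuli are unique up to isotopy.

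If there are no annuli, or if their slope is not longitudinal, the marked core is also unique up to isotopy. Otherwise we are in case (A) and their slope is $s$. Each possible core is then parallel to a curve of $\partial E$, and the Dehn surgery is a twist along that curve. It does not change the homeomorphism type of $E$. So, for given $r$, goodness does not depend on the choices.

Now let $V_r\subset V_{r'}$ be two possible solid tori. Surger along the trivial curves of $T_{r'}$ and clean at $r$, marking a core $\gamma$. Then compress as far as possible in $V_{r'}-\gamma$, which does not affect goodness. What remains in $V_{r'}$ consists of annuli and tori parallel to $T_{r'}$.

An innermost such torus bounds a solid torus with core $\gamma$. This solid torus is a component of the subbody, because essential compressions are made into the subbody. It remains a solid torus after any surgery on $\gamma$, so it may be deleted without affecting goodness. We arrive at a cleaning at $r'$. Hence goodness does not depend on $r$.

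*Step 4. Following the sweepout.*

Clean $S_t$ in all the blocks and inner tubes of $C$. By Steps 2 and 3, changing one choice at a time, whether the result is good depends only on $t$. A cleaning for $t$ also serves for nearby parameters, up to an isotopy missing the marking. So the answer is independent of $t$.

At $t=1$ we may assume that $S_t$ bounds a very thin neighbourhood of a graph transverse to the cross-sections and to the chosen tori. Cleaning cuts this graph at the crossing points, and removes its parts in the solid tori $V_r$. The resulting subbody is a neighbourhood of a graph and misses the marking, so it is good.

At $t=0$ no cleaning is needed, and the subbody is $C$ minus a collar. Hence $C$ remains a handlebody.

In the one-sided case, one handlebody bounded by $\Sigma$ is $C$ with a 1-handle attached. The other is thin, and contains no block and no inner tube. So in both cases $\Sigma$ remains a Heegaard surface after the regluings considered so far.

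*Step 5. The remaining free tubes.*

These meet $\Sigma$ in annuli, possibly with a handle, and we reglue them one at a time. Let $\gamma$ be the core of such a tube, and let $H$ be the handlebody containing it at the current stage. By Lemma 3b), an annulus in the tube, with interior disjoint from $\Sigma$, joins a curve of $\Sigma$ to a curve of short slope on a thin neighbourhood of $\gamma$.

If this slope is longitudinal, we are in case (A) and the slope is $s$. The regluing is then a twist along a curve parallel to $\partial H$, and $H$ remains a handlebody.

Otherwise, let $W\subset H$ be a regular neighbourhood of the annulus together with the thin neighbourhood of $\gamma$. It is a solid torus with core $\gamma$, whose frontier $A$ is an annulus winding at least twice along it.

The annulus $A$ is incompressible in $H$, since $H$ contains no punctured lens space. So it is boundary-compressible, necessarily away from $W$. The boundary compression gives a disc which cuts off from $H$ a solid torus with core $\gamma$. Hence every Dehn surgery on $\gamma$ leaves $H$ a handlebody. ∎

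*Proof of Theorem 1.* Fix a large $n$ in the final subsequence. By Proposition 11, $(M,Y,\Sigma,\Sigma')$ is a template. By Lemma 10, it carries every term of the subsequence. As explained in Section 3, this proves the hyperbolic case, and Lemma 2 gives the rest. ∎

## 8. Equivalence of diagrams and of 6-tuples

Two Heegaard splittings $(M,\Sigma)$ and $(M',\Sigma')$ are *equivalent* if the pairs are homeomorphic. For diagrams, this relation is generated by homeomorphisms of the surface, isotopies, handle slides and the exchange of the two systems of curves. None of these changes the genus.

**Corollary 12.** *For every $g\ge2$ there is a finite set of genus $g$ moves with the following property. Let two Heegaard splittings of genus $g$ be given, one of which represents a non-Haken manifold. They represent homeomorphic manifolds if and only if, up to equivalence, they coincide or differ by one of these moves.*

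*Proof.* Take the templates of Theorem 1, and stabilize both surfaces up to genus $g$ in small balls missing $Y$. The resulting moves preserve the manifold.

Conversely, consider two genus $g$ splittings of a non-Haken manifold $M$. If $M$ is $S^3$ or a lens space, they are equivalent [W1], [BO]. Otherwise each is a stabilization, possibly trivial, of an irreducible splitting of genus at least two [W1]. These irreducible splittings are strongly irreducible [CG], so a template of Theorem 1 carries them. Since stabilization is unique up to isotopy, the stabilized template carries the given pair. ∎

An admissible 6-tuple defines a crystallization, whose regular embedding is a Heegaard surface of genus two of the represented manifold [CaG], [GMN].

**Corollary 13.** *There is a finite set of genus two moves with the following property. Let $f,f'$ be admissible 6-tuples, and suppose that $f$ represents an atoroidal manifold, Haken or not. Then $f$ and $f'$ represent the same manifold if and only if their Heegaard splittings, up to equivalence, coincide or differ by one of these moves.*

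*Proof.* A weakly reducible splitting of genus two is reducible. An irreducible manifold with such a splitting is $S^3$ or a lens space, and all its genus two splittings are equivalent. In every other case both splittings are strongly irreducible, and Theorem 1 applies. ∎
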